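\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\flip}{\operatorname{flip}}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
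\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Th}{\Theta}
\renewcommand{\phi}{\varphi}
\renewcommand{\o}{\otimes}
\newcommand{\inv}{^{-1}}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{maincor}[theo]{Corollary}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\numberwithin{equation}{section}

\title{Quantum $\SL(n,\C)$'s and Belavin--Drinfeld triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, for every $n$, the quantum $\SL(n,\C)$'s whose parameter satisfies
$q^2\ne1$. The underlying result on fiber functors holds in all Dynkin types.
Towards the case $q^2=1$, we prove that a reductive group with a minimal Hopf
$2$-cocycle has a torus as its identity component.
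\end{abstract}

\maketitle

\section*{Introduction}

Ohn \cite{O1,O2} classified the quantum $\SL(3)$'s. This paper deals with the
same problem for $\SL(n)$, with $n$ arbitrary.

A quantum $\SL(n)$ is a Hopf algebra whose comodules have the dimensions and
the fusion rules of the modules of $\SL(n,\C)$ (Definition~\ref{def}). By a
theorem of Kazhdan and Wenzl \cite{KW}, it has a \emph{parameter} $q$, with
$q^2$ well defined up to inversion. Either $q^2=1$, or $q$ is not a root of
unity.

In the second case, the answer involves the following data. Let
$\Pi\subset Q\subset P$ be the simple roots, the root lattice and the weight
lattice. Let $\sig:Q\times P\to\C^\times$ be bimultiplicative, with
$\sig(\ga,\ga)=1$ for $\ga\in Q$. Each $\ga\in Q$ defines two characters of $P$,
\[
K_\ga(\la)=q^{(\ga,\la)}\sig(\ga,\la),\qquad
K'_\ga(\la)=q^{-(\ga,\la)}\sig(\ga,\la).
\]
Let $\Ga_\sig$ be the set of $\al\in\Pi$ such that $K'_\al=K_{T\al}$ for some
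(necessarily unique) $T\al\in\Pi$. A \emph{datum} is a pair $(\sig,\Ga)$ with
$\Ga\subset\Ga_\sig$. Then $(\Ga,T\Ga,T)$ is automatically a Belavin--Drinfeld
triple, and an explicit twist \eqref{JGamma} yields a Hopf algebra
$\A_q(\sig,\Ga)$.

\begin{theo}
\label{main}
Let $n\ge2$, and let $q\in\C^\times$ not be a root of unity.
\begin{enumerate}
\item[(a)] Each $\A_q(\sig,\Ga)$ is a quantum $\SL(n)$ with parameter $q$.
\item[(b)] Every quantum $\SL(n)$ with parameter $q$ is isomorphic to some
$\A_q(\sig,\Ga)$.
\item[(c)] Two data give isomorphic Hopf algebras if and only if they are equal
or are exchanged by the automorphism of the Dynkin diagram.
\end{enumerate}
\end{theo}

We deduce this from a statement valid for every simple Lie algebra $\g$. Let
$\CC_q^\om$ be the category of finite-dimensional $U_q(\g)$-modules of type~1,
with its associator multiplied by a $3$-cocycle $\om$ on $P/Q$. A $2$-cochain
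$c$ on $P$ with $\partial c=\om$ determines a $\sig$ as above, and each
$\Ga\subset\Ga_\sig$ then gives a fiber functor $F_{c,\Ga}$ on $\CC_q^\om$.

\begin{theo}
\label{fiber}
If $q$ is not a root of unity, every dimension-preserving fiber functor on
$\CC_q^\om$ is isomorphic to some $F_{c,\Ga}$. Moreover,
$F_{c,\Ga}\simeq F_{c',\Ga'}$ if and only if $c'/c$ is a coboundary and
$\Ga=\Ga'$.
\end{theo}

The classification problem goes back to Woronowicz \cite{Wo}. For $n\ge4$, the
closest earlier result is due to Neshveyev and Yamashita \cite{NY2}. They
treated \emph{compact} quantum groups with $q^2\ne1$, and \emph{unitary} fiber
functors; only $\Ga=\emptyset$ occurs there. Theorem~\ref{fiber} is a nonformal
counterpart of the classification of $r$-matrices in \cite{BD}: we do not assume
that the functor is a deformation of the usual one. The twists themselves are
those of Etingof, Schedler and Schiffmann \cite{ESS} (see also \cite{Ho}). What
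is new is that there are no others.

When $q^2=1$, one is led to Hopf $2$-cocycles on algebraic groups. Each of them
comes from a \emph{minimal} cocycle on a closed subgroup, its \emph{support}
\cite[Theorem~3.1]{G1}. The next result answers a question of Etingof and Gelaki
\cite[Question~7.2]{EG1}. It was obtained in \cite{G2} for deformations of the
trivial cocycle.

\begin{theo}
\label{torus}
If a complex reductive group, not necessarily connected, has a minimal Hopf
$2$-cocycle, then its identity component is a torus.
\end{theo}

\begin{maincor}
\label{classical}
A quantum $\SL(n)$ with $q^2=1$ is of the form $\OO(\GL(n))^J/(\det-1)$, where
the support $H$ of the cocycle $J$ either has a torus as its identity component
or lies in a proper parabolic subgroup. For a compact quantum group, the
identity component of $H$ is always a torus.
\end{maincor}

Cocycles on groups with toral identity component are classified in \cite{G2}.
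So Theorem~\ref{torus} settles the case of reductive support, and reduces to
\cite{G2} the compact case left open in \cite{NY2}. We do \emph{not} classify
the cocycles with nonreductive support, so for $q^2=1$ our results do not
contain Ohn's list. No comparable list can be expected for all $n$, since every
space of $a\times b$ matrices ($a+b=n$) with a symplectic form yields such a
cocycle \cite[Section~5]{EG1}.

Here is the plan. Section~\ref{recoll} collects standard facts, and
Section~\ref{twists} constructs the functors $F_{c,\Ga}$. In
Section~\ref{triang}, we show that every dimension-preserving fiber functor is
given by a triangular twist. Section~\ref{stable} establishes a nondegeneracy
property of this twist. Theorems \ref{fiber} and~\ref{main} follow in Sections
\ref{prooffiber} and~\ref{proofmain}. Section~\ref{prooftorus}, which proves
Theorem~\ref{torus} by reduction modulo $p$, can be read separately. The
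Appendix contains a result on eigenvalues that is used in
Section~\ref{triang}.

{\bf Conventions.}
The ground field is $\C$, except in Section~\ref{prooftorus}. Fiber functors are
exact, faithful and monoidal. Short roots have square length $2$, $\rho$ is the
half-sum of the positive roots, $q_\al=q^{(\al,\al)/2}$, and $P^+$ is the set of
dominant weights. We put $\La=P^+\cap Q$. The \emph{degree} of a weight $\mu$
is $\deg\mu=(2\rho,\mu)$. A dominant weight is \emph{large} if all its
coordinates are large enough.

\section{Recollections}
\label{recoll}

\begin{df}
\label{def}
A \emph{quantum $\SL(n)$} is a cosemisimple Hopf algebra whose simple comodules
can be indexed by the dominant weights of $\SL(n)$ so that their dimensions, and
the multiplicities in their tensor products, are those of $\SL(n)$.
\end{df}

The theorem of \cite{KW} (see also \cite{NY1}) says that a rigid semisimple
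monoidal category with the fusion rules of $\SL(n)$ is equivalent to some
$\CC_q^\om$ for $\g=\mathfrak{sl}_n$. Here $q^2=1$ or $q$ is not a root of unity.
The category determines $q$ up to $q\mapsto\pm q^{\pm1}$, and any of these values
may be used.

Until the end of Section~\ref{proofmain}, $q$ is not a root of unity. We fix a
homomorphism $\val:\C^\times\to\Q$ with $\val(q)=1$. We give $U_q=U_q(\g)$ the
coproduct $\Delta E_\al=E_\al\o q^\al+1\o E_\al$,
$\Delta F_\al=F_\al\o1+q^{-\al}\o F_\al$, where $q^\ga$ acts on the weight $\la$
by $q^{(\ga,\la)}$.

Take $\om$ normalized. Since $P/Q$ is generated by two elements, $\om$ has
trivial class in $H^3(P,\C^\times)=\Hom(\bigwedge^3P,\C^\times)$. So
$\om=\partial c$ for a normalized cochain $c$ on $P$. As $\partial c=1$ whenever
one argument is in $Q$, the function
\[
\sig(\ga,\la)=c(\la,\ga)/c(\ga,\la)\qquad(\ga\in Q,\ \la\in P)
\]
is bimultiplicative. Every $\sig$ occurs for some $\om$. Indeed, choose
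representatives $a,b,\dots$ of $P/Q$, including $0$, and a bicharacter $c_0$ of
$Q$ with $c_0(\de,\ga)/c_0(\ga,\de)=\sig(\ga,\de)$. Then take
$c(a+\ga,b+\de)=\sig(\de,a)c_0(\ga,\de)c_0(\ga+\de,\eps)$, where $\eps\in Q$ is
such that $a+b-\eps$ is a representative.

As in \cite{NY1}, replace $\Delta$ by $c\inv\Delta c$. On vectors of weight
$\la$, put $e_\al=c(\la,\al)E_\al$ and $f_\al=c(\al,\la-\al)\inv F_\al$. Then
\begin{gather*}
[e_\al,f_\be]=\de_{\al\be}\,\frac{K_\al-K'_\al}{q_\al-q_\al\inv},\\
\Delta e_\al=e_\al\o K_\al+1\o e_\al,\qquad
\Delta f_\al=f_\al\o1+K'_\al\o f_\al.
\end{gather*}
This identifies $\CC_q^\om$ with a category $\CC_\sig$ of $P$-graded modules over
a Hopf algebra $U$ that depends only on $q$ and $\sig$. Note that
\begin{equation}
\label{KK}
K_\ga(\de)K'_\de(\ga)=1,\qquad
K_\ga(\ga)=q^{(\ga,\ga)}=K'_\ga(\ga)\inv\qquad(\ga,\de\in Q).
\end{equation}
In particular, the $K'_\nu$ with $\nu\in\La$ separate weights.

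Let $U^+$ and $U^-$ be generated by the $e_\al$ and by the $f_\al$, and let
$U^\pm_k$ be their parts of degree $\pm k$. A weight vector of $U^\pm$ acts as
the product of a weight vector of $U_q^\pm$ and a nowhere vanishing function of
the weight. We write $V(\be)$ for weight spaces, and $V_d$ for the part of $V$ of
degree $d$. For $\la\in P^+$, let $V_\la$ be the simple module with highest vector
$v_\la$, and $V_{-\la}$ the one with lowest vector $y_\la$ of weight $-\la$. The
coordinate functionals of these vectors are $v_\la^*$ and $y_\la^*$. The
\emph{Cartan maps} $i:V_{\la+\mu}\to V_\la\o V_\mu$ and
$m:V_\la\o V_\mu\to V_{\la+\mu}$ exchange $v_{\la+\mu}$ and $v_\la\o v_\mu$.

The following facts are standard for $U_q$ \cite{Ja,Lu}, and pass to $U$ by
twisting.

(F1) Fix $k$, and let $\la$ be large. Then $a\mapsto av_\la$ and
$a\mapsto y_\la^*a$ are injective on $U_k^-$, and $a\mapsto v_\la^*a$ and
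$a\mapsto ay_\la$ are injective on $U^+_k$. In each case, the image is the whole
homogeneous part of the relevant degree. Apart from multiples of the generators,
$U^\pm$ has no skew-primitive weight vector of nonzero weight.

(F2) Fix $V$ and $\be$. For large $\nu$, the map
$\phi\mapsto v_{\nu+\be}^*\phi(v_\nu\o\cdot\,)$ is a bijection from
$\Hom(V_\nu\o V,V_{\nu+\be})$ onto $V(\be)^*$. For large $\mu$, every vector of
$V(\be)$ is of the form $\phi(v_{\mu+\be}\o y_\mu)$, and every functional on
$V(\be)$ is of the form $(y_\mu^*\o v_{\mu+\be}^*)\psi$, for suitable morphisms
$\phi,\psi$.

(F3) There is a quasi-$R$-matrix
$\Th=\sum_\ga\Th'_\ga\o\Th''_\ga=1-\sum_\al(q_\al-q_\al\inv)e_\al\o f_\al+\cdots$,
with $\Th'_\ga\in U^+$ of weight $\ga$ and $\Th''_\ga\in U^-$ of weight $-\ga$.
Write $X_{12,3}=(\Delta\o1)X$ and $X_{1,23}=(1\o\Delta)X$. Put
$\Th_{13}^K=\sum\Th'_\ga\o K_\ga\o\Th''_\ga$, and define $\Th_{13}^{K'}$ likewise.
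Then
\begin{equation}
\label{theta}
\Th_{12,3}=\Th_{23}\Th_{13}^K,\qquad
\Th_{1,23}=\Th_{12}\Th_{13}^{K'},\qquad
\Th_{12,3}\Th_{12}=\Th_{1,23}\Th_{23}.
\end{equation}
For $\Ga\subset\Pi$, the subalgebras of $U^\pm$ generated by the $e_\al$, resp.\
the $f_\al$, with $\al\in\Ga$, and the terms of $\Th$ that lie in them, depend
only on the $q_\al$ and the $K_\al(\be)$ with $\al,\be\in\Ga$.

(F4) Let $\CC_0$ consist of the modules with weights in $Q$. If $V$ or $W$ is in
$\CC_0$, there is a braiding $R_{V,W}=\flip\circ B\Th\inv$. Here $B$ acts on
$V(\la)\o W(\mu)$ by $K_\mu(\la)$ if $\mu\in Q$, and by $K'_\la(\mu)\inv$ if
$\la\in Q$. The hexagon identities hold whenever their terms are defined. For
$\la\in\La$, the square of $R_{V_\la,V_\la}$ acts on a summand $V_\mu$ by
$q^{(\mu,\mu+2\rho)-2(\la,\la+2\rho)}$.

(F5) The element $q^{2\rho}$ is a pivotal structure. It gives every fiber functor
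$F$ a tensor automorphism $g$, which implements the squared antipode of the
associated Hopf algebra, and which is respected by isomorphisms of fiber
functors. We have $\tr(g|F(V))=\tr(q^{2\rho}|V)$. The left partial trace of the
braiding is
\begin{equation}
\label{ptr}
(\tr\o1)\bigl((g\inv\o1)F(R_{V_\la,V_\la})\bigr)=q^{(\la,\la+2\rho)}
\qquad(\la\in\La).
\end{equation}

\section{The twist attached to a datum}
\label{twists}

A \emph{twist} is a natural automorphism $J$ of the vector spaces $V\o W$, equal
to $1$ when a factor is the unit object, such that
\begin{equation}
\label{cocycle}
J_{12,3}J_{12}=J_{1,23}J_{23}.
\end{equation}
It is a tensor structure on the forgetful functor of $\CC_\sig$. We call a series
$1+\sum_{k>0}J_k$ with $J_k\in U_k^+\o U_k^-$ \emph{triangular}.

Define a skew-symmetric endomorphism $\Sigma$ of $P\o\Q$ by
$\val\sig(\ga,\la)=(\Sigma\ga,\la)$. Put
$\ell(\eta)=-\frac12\hgt\bigl((\Sigma+1)\eta\bigr)$, where $\hgt$ is the height.
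If $K_\de=K'_\ga$ on $Q$, then $(\Sigma+1)\de=(\Sigma-1)\ga$, whence
\begin{equation}
\label{level}
(\Sigma+1)(\de-\ga)=-2\ga,\qquad\ell(\de-\ga)=\hgt\ga.
\end{equation}
The \emph{level} of an operator on $V\o W$ of total weight $\eta$ is
$\ell(\eta)$.

Let $(\sig,\Ga)$ be a datum. By \eqref{level}, the vectors $T\al-\al$
($\al\in\Ga_\sig$) are linearly independent, and $T$ has no cycles. By
\eqref{KK}, $T$ is injective, and
\[
K_{T\al}(T\be)=K'_\al(T\be)=K_{T\be}(\al)\inv=K'_\be(\al)\inv=K_\al(\be).
\]
Hence $T$ is an isometry, and it preserves degrees. By (F3), there are algebra
endomorphisms $\tau$ of $U^+$ and $\tau^*$ of $U^-$ with $\tau e_\al=e_{T\al}$
and $\tau^*f_{T\al}=f_\al$ for $\al\in\Ga$, killing the other generators. They
satisfy $(\tau\o1)\Th=(1\o\tau^*)\Th$, and they are nilpotent on the generators.
So the product
\begin{equation}
\label{JGamma}
J_\Ga=(\tau\o1)(\Th\inv)\cdot(\tau^2\o1)(\Th\inv)\cdot(\tau^3\o1)(\Th\inv)\cdots
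\end{equation}
is finite and triangular, and
\begin{equation}
\label{first}
J_\Ga=1+\sum_{\al\in\Ga}(q_\al-q_\al\inv)\,e_{T\al}\o f_\al
+(\text{terms of levels }2,3,\dots).
\end{equation}

\begin{prop}
\label{exist}
$J_\Ga$ is a twist.
\end{prop}

\begin{proof}
We adapt the argument of \cite{ESS} to our parameters. Write $J=J_\Ga$, so that
$J=(\tau\o1)(\Th\inv J)=(1\o\tau^*)(\Th\inv J)$. On series $X$ in
$U^+\o U\o U^-$, define
\[
\mathsf P(X)=\tau_1(\Th_{1,23}\inv X),\qquad
\mathsf P^*(X)=\tau^*_3(\Th_{12,3}\inv X),
\]
where a subscript on $\tau$ or $\tau^*$ indicates the factor acted upon. By
\eqref{theta}, $\mathsf P\mathsf P^*$ and $\mathsf P^*\mathsf P$ are
$\tau_1\tau_3^*$ followed by left multiplication by the inverses of
\[
\tau_1\tau_3^*(\Th_{12,3}\Th_{12})\,\tau_1(\Th_{13}^{K'})
\quad\text{and}\quad
\tau_1\tau_3^*(\Th_{1,23}\Th_{23})\,\tau_3^*(\Th_{13}^K).
\]
These two elements are equal, by \eqref{theta} and because $K_{T\al}=K'_\al$. So
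$\mathsf P$ and $\mathsf P^*$ commute.

By nilpotency, a fixed point of $\mathsf P$ (resp.\ $\mathsf P^*$) is determined
by its part of degree $0$ in the first (resp.\ third) factor. Now
$X=J_{12,3}J_{12}$ is fixed by $\mathsf P^*$, hence so is $\mathsf PX$. Both have
$J_{12}$ as their part of degree $0$ in the third factor, so $\mathsf PX=X$.
Finally, $X$ and $J_{1,23}J_{23}$ are both fixed by $\mathsf P$, and both have
$J_{23}$ as their part of degree $0$ in the first factor.
\end{proof}

We let $F_{c,\Ga}$ be the forgetful functor of $\CC_\sig\simeq\CC_q^\om$, with
tensor structure $J_\Ga$. We let $\A_q(\sig,\Ga)$ be its Hopf algebra, that is,
the coalgebra of matrix coefficients of $\CC_\sig$ with the product dual to
$J_\Ga\inv\Delta J_\Ga$.

\section{Highest vectors and the triangular form}
\label{triang}

Let $F$ be a dimension-preserving fiber functor on $\CC_q^\om$. Choose $c$, view
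$F$ as a functor on $\CC_\sig$, and identify $F(V)\o F(W)$ with $F(V\o W)$. Let
$F(V)_d$ be the sum of the generalized eigenspaces of $g$ whose eigenvalue $x$
has $\val(x)=d$. This grading is natural and compatible with tensor products. By
(F5) and Proposition~\ref{eigen},
\[
\dim F(V)_d=\dim V_d.
\]
We say that $F(V_\la)_{\deg\la-k}$ has \emph{depth} $k$. Its dimension is at most
$\dim U_k^-$. The part of depth $0$ is a line. Choose a generator $x_\la$ of it,
and let $x_\la^*$ be the corresponding coordinate functional.

We have $x_\la\o x_\mu=z(\la,\mu)F(i)x_{\la+\mu}$ for a $2$-cocycle $z$ on the
free commutative monoid $P^+$. After rescaling the $x_\la$, $z$ is the restriction
of a bicharacter of $P$. Absorbing this bicharacter into $c$, \emph{we may and do
assume that $z=1$}.

For $\nu\in\La$, define natural degree-preserving operators on $F(V)$ by
\[
L_\nu^+v=(1\o x_\nu^*)F(R_{V_\nu,V})(x_\nu\o v),\qquad
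L_\nu^-v=(1\o x_\nu^*)F(R_{V,V_\nu}\inv)(x_\nu\o v).
\]

\begin{lem}
\label{spectrum}
$L^-_{2\rho}$ is invertible, and the only eigenvalue of
$(L^-_{2\rho})\inv L^+_{2\rho}$ on $F(V)_d$ is $q^{2d}$.
\end{lem}

\begin{proof}
Let $Z$ be a natural degree-preserving endomorphism of $F$ with the following two
properties. First, $Zx_\la=\xi(\la)x_\la$ for a character $\xi$ of $P$. Second,
on $F(V)\o F(W)$, the operator $Z-Z\o Z$ strictly raises the degree of the first
factor. We claim that the eigenvalues of $Z$ on $F(V)_d$ are the $\xi(\mu)$, where
$\mu$ runs over the weights of $V_d$, with multiplicities.

Let $C_k(\la)$ be the multiset of eigenvalues of $Z/\xi(\la)$ in depth $k$ of
$F(V_\la)$, viewed in the monoid ring of $(\C,\times)$. Let $D_k(\la)$ be its
difference with the predicted multiset. We have $D_0=0$; assume that $D_j=0$ for
$j<k$. By the second property, eigenvalues multiply in tensor products. Compare
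the parts of depth $k$ in $V_\la\o V_\mu=V_{\la+\mu}\oplus\cdots$. The other
summands only contribute through depths less than $k$, so
$D_k(\la)+D_k(\mu)=D_k(\la+\mu)$. Since $D_k$ has bounded coefficients, it
vanishes. This proves the claim.

The operators $L_\nu^\pm$ have the second property by the hexagon identities,
because $x_\nu$ has top degree. They have the first one because $z=1$, with
$\xi=(K'_\nu)\inv$ and $\xi=K_\nu\inv$ respectively. Hence $L_\nu^-$ is invertible.
The claim then applies to $(L_\nu^-)\inv L_\nu^+$, with
$\xi(\mu)=q^{2(\nu,\mu)}$.
\end{proof}

The next step recovers $V$ from the highest components of the modules
$V_\nu\o V$. A similar idea is used for invariant cocycles in \cite{NT}.

\begin{prop}
\label{gauge}
There is a natural degree-preserving isomorphism $\Psi:F(V)\to V$ such that
$\Psi(x_\nu\o v)=v_\nu\o\Psi(v)$ for all $\nu\in P^+$.
\end{prop}

\begin{proof}
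Let $v\in F(V)_d$, and let $\nu$ be large. By (F2), there is a unique
$\Psi(v)\in V_d$ such that
\begin{equation}
\label{Psi}
x^*_{\nu+\be}F(\phi)(x_\nu\o v)=v^*_{\nu+\be}\phi(v_\nu\o\Psi(v))
\end{equation}
for all $\be$ of degree $d$ and all $\phi:V_\nu\o V\to V_{\nu+\be}$. For degree
reasons, $F(\phi)(x_\nu\o v)$ is a multiple of $x_{\nu+\be}$. As $z=1$, neither
side of \eqref{Psi} changes if we replace $\nu$ by $\nu'+\nu$ and $\phi$ by
$m(1\o\phi)(i\o1)$. So $\Psi$ is independent of $\nu$. It is clearly natural, and
$\Psi(x_\la)=v_\la$. Applying \eqref{Psi} to $\phi(i\o1)$, for
$\phi:V_\nu\o V_\mu\o V\to V_{\nu+\be}$, gives $\Psi(x_\mu\o v)=v_\mu\o\Psi(v)$.

It remains to prove injectivity. Suppose that $0\ne v\in F(V_\la)$ is in the
kernel and has depth $k>0$, with $k$ minimal over all $\la$. Take $\nu=2\rho$.
Then $x_\nu\o v$ is in the kernel too. Its components in the summands of
$V_\nu\o V_\la$ other than $V_{\nu+\la}$ have depth less than $k$, so they vanish.
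On $V_{\nu+\la}$, the double braiding is $q^{2(\nu,\la)}$. Therefore
$L^+_\nu v=q^{2\deg\la}L_\nu^-v$. This contradicts Lemma~\ref{spectrum}, since $v$
has degree $\deg\la-k$.
\end{proof}

Through $\Psi$, $F$ becomes the forgetful functor with a degree-preserving twist
$J$ such that $J(v_\nu\o w)=v_\nu\o w$.

\begin{prop}
$J$ is triangular.
\end{prop}

\begin{proof}
Let $u$ be a natural endomorphism of the forgetful functor, of weight $\ga$, such
that $u(v_\nu\o v)=v_\nu\o uv$ for all $\nu$ and $v$. We show that $u\in U^+$. For
large $\mu$, (F1) gives $uy_\mu=a_\mu y_\mu$ with $a_\mu\in U^+$ of weight $\ga$.
Write a given weight vector as $v=\phi(v_{\mu+\be}\o y_\mu)$, using (F2). Then
$uv=\phi(v_{\mu+\be}\o a_\mu y_\mu)=a_\mu v$. So on each module, $u=a_\mu$ for all
large $\mu$. By (F1), $a_\mu$ is eventually constant. The transposed argument
shows that $u\in U^-$ if $(1\o v_\nu^*)u=u(1\o v_\nu^*)$ for all $\nu$.

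Applying \eqref{cocycle} to $v_\nu\o v\o w$ gives
$J_{12,3}(v_\nu\o v\o w)=v_\nu\o J(v\o w)$. So the weight components of the first
leg of $J$ lie in $U^+$. The component of weight $0$ is $1$, because
$J(v_\nu\o w)=v_\nu\o w$. In the other components, the second leg lowers the
degree, so $(1\o v_\nu^*)J=1\o v_\nu^*$. Composing \eqref{cocycle} with
$1\o1\o v_\nu^*$ now gives $(1\o1\o v_\nu^*)J_{1,23}=J_{12}(1\o1\o v_\nu^*)$.
Hence the second leg lies in $U^-$.
\end{proof}

\section{Stable subspaces}
\label{stable}

Put $\bar J=\Th\inv J$, which is again triangular. The image of the braiding
under $F$ is
\begin{equation}
\label{RJ}
R^J=J\inv RJ=J\inv\circ\flip\circ B\bar J.
\end{equation}
Let $I^+\subset U^+$ be the span of the first legs of the $(J\inv)_k$, and
$I^-\subset U^-$ the span of the second legs of the $\bar J_k$, for $k\ge0$. Our
goal is to show that $I^-=U^-$. This is where we use that the grading comes from
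$g$: the statement fails for the triangular twist $J=\Th$.

Let $\HH_V\subset\End V$ be the span of the operators
$(1\o\xi)R^J_{W,V}(w\o\cdot\,)$, for $W\in\CC_0$, $w\in W$ and $\xi\in W^*$. By
the hexagon identity, it is a unital algebra. A subspace $M\subset V$ is
\emph{stable} if it is invariant under $\HH_V$, that is, if
$R^J(W\o M)\subset M\o W$ for all $W\in\CC_0$.

\begin{lem}
\label{crit}
A subspace is stable if and only if it is graded by weights and invariant under
$I^+$ and $I^-$. If $M\subset V$ is stable, so is $M\o W\subset V\o W$, for any
$W$.
\end{lem}

\begin{proof}
Sufficiency is clear from \eqref{RJ}. For $\nu\in\La$ and $w\in V_\nu$,
triangularity gives
\begin{align}
R^J(v_\nu\o v)&=J\inv\bigl((K'_\nu)\inv v\o v_\nu\bigr),\notag\\
\label{row}
(1\o v_\nu^*)R^J(w\o v)&=(K'_\nu)\inv(v_\nu^*\o1)\bar J(w\o v).
\end{align}
In particular, $L_\nu^+=(K'_\nu)\inv$ lies in $\HH_V$, so a stable $M$ is graded.
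For large $\nu$, the two formulas and (F1) show that $M$ is invariant under $I^+$
and $I^-$. By the hexagon identity, $J(M\o W)$ is stable. It equals $M\o W$,
because $M$ is invariant under $I^+$.
\end{proof}

Let $\B\subset U_q$ be the algebra of elements that preserve all stable subspaces
of all modules. It contains the Cartan part $U_q^0$. The weight components of the
elements of $I^\pm$ preserve stable subspaces, so they lie in $\B$ up to functions
of the weight. Finite-dimensional modules separate the points of $U_q$, and
twisting by $c$ does not move the graded subspace $M\o W$. So Lemma~\ref{crit}
shows that $\B$ is a right coideal for the original coproduct of $U_q$. The same
then holds for $\B^+=\B\cap U_q^{\ge0}$ and $\B^-=\B\cap U_q^{\le0}$.

Call $E\in U_q$ a \emph{root vector} if its weight is a root $\be$ and
$[E,E']=(q^\be-q^{-\be})/(q_\be-q_\be\inv)$ for some $E'$ of weight $-\be$.
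Heckenberger and Schneider \cite[Theorem~7.3]{HS} proved that, for $q$ not a root
of unity, the right coideal subalgebras of $U_q^{\ge0}$ containing $U_q^0$ are the
algebras $U_q^+[w]U_q^0$, with $w$ in the Weyl group. These are generated by
$U_q^0$ and by images of the $E_\al$ under Lusztig's automorphisms, which are root
vectors. The antipode and the Cartan involution preserve root vectors. So the
last conclusion holds for left and right coideals, in either Borel part. Thus
\emph{$\B^+$ and $\B^-$ are generated by $U_q^0$ and root vectors}.

\begin{lem}
\label{sl2}
Let $M\subset V$ be graded and invariant under a root vector $E$ of weight $\be$.
Let $\varpi$ be the sum of the weights of $M$, with multiplicities. Then
$(\varpi,\be)\ge0$, and equality implies that $M$ is invariant under $E'$.
\end{lem}

\begin{proof}
Let $M^j$ be the part of $M$ whose weights pair to $j$ with the coroot of $\be$.
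By the representation theory of $U_{q_\be}(\mathfrak{sl}_2)$, the map
$E^j:M^{-j}\to M^j$ is injective for $j>0$. This gives the inequality. In case of
equality, all these maps are bijective. Then $M$ is spanned by the vectors $E^rv$
with $r\ge0$, $v\in M^{-j}$, $j\ge0$ and $E^{j+1}v=0$. Such a $v$ is killed by
$E'$.
\end{proof}

\begin{prop}
\label{good}
Every stable subspace is invariant under all the $f_\al$.
\end{prop}

\begin{proof}
Suppose that a stable $M$ is not invariant under $f_\al$. The component of
$\Th=J\bar J\inv$ along $e_\al\o f_\al$ is nonzero, and it is the difference of
those of $J$ and $\bar J$. That of $\bar J$ vanishes, since otherwise $f_\al$
would preserve $M$. So that of $J\inv$ does not, and $e_\al$ preserves $M$.
Lemma~\ref{sl2} gives $(\varpi,\al)>0$, where $\varpi$ is the sum of the weights
of $M$.

Now apply Lemma~\ref{sl2} to the root vectors that generate $\B^\pm$. It shows that
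every weight $\ga$ of $\B^\pm$, hence of $I^\pm$, satisfies $(\varpi,\ga)\ge0$.
Choose $N>0$ with $N\varpi\in Q$, and let $\la\in\La$ be conjugate to $N\varpi$.
Among the weights of $V_\la$, the form $(\varpi,\cdot\,)$ attains its maximum only
at $N\varpi$. So the line $V_\la(N\varpi)=\C v$ is stable, by Lemma~\ref{crit}.
Write $R^J(w\o v)=v\o\phi(w)$ for $w\in V_\la$.

The automorphism $g$ commutes with the $L^+_\nu=(K'_\nu)\inv$, so it preserves
weight spaces. Thus $gv=av$, with $\val(a)=\deg(N\varpi)$. Evaluating \eqref{ptr}
on $v$ gives $\phi(g\inv v)=q^{(\la,\la+2\rho)}v$. Therefore
\[
R^J(v\o v)=a\,q^{(\la,\la+2\rho)}\,v\o v.
\]
By (F4), every eigenvalue $x$ of $R_{V_\la,V_\la}$ has $\val(x)\le(\la,\la)$, the
maximum being attained on $V_{2\la}$. Hence $\deg(N\varpi)\le-\deg\la$. So
$N\varpi$ is the lowest weight of $V_\la$, and it is antidominant. This
contradicts $(\varpi,\al)>0$.
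\end{proof}

\begin{cor}
\label{nondeg}
$I^-=U^-$; that is, each tensor $\bar J_k\in U^+_k\o U^-_k$ is nondegenerate.
\end{cor}

\begin{proof}
Let $v\in V=V_{-\mu}$ satisfy $y_\mu^*(I^-v)=0$. By \eqref{RJ}, the stable subspace
$\HH_Vv$ lies in the kernel of $y_\mu^*$. By Proposition~\ref{good}, a nonzero
stable subspace of $V$ contains $y_\mu$. So $v=0$. Thus $y_\mu^*I^-=V^*$ for all
$\mu$, and (F1) concludes the proof.
\end{proof}

\section{Proof of Theorem~\ref{fiber}}
\label{prooffiber}

We keep the notation of the last two sections.

\begin{prop}
\label{cone}
The level of every component of $J-1$ is a positive integer.
\end{prop}

\begin{proof}
By Corollary~\ref{nondeg}, there are unique endomorphisms $\tau'$ of the $U_k^-$
with $J_k=(1\o\tau')\bar J_k$. For $\mu\in\La$ and $w\in V_\mu$, define elements of
$U^-$ by
\[
j(w)=(v_\mu^*\o1)J(w\o\cdot\,),\qquad
\bar\jmath(w)=(v_\mu^*\o1)\bar J(w\o\cdot\,).
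\]
Then $j=\tau'\bar\jmath$. The $\bar\jmath(w)$ exhaust $U^-$, by (F1) and
Corollary~\ref{nondeg}. By \eqref{row} and its analogue for the inverse braiding,
\begin{align*}
M^+(w)&:=(1\o v_\mu^*)R^J_{V_\mu,V}(w\o\cdot\,)=(K'_\mu)\inv\bar\jmath(w),\\
M^-(w)&:=(1\o v_\mu^*)(R^J_{V,V_\mu})\inv(w\o\cdot\,)=K_\mu\inv j(w).
\end{align*}
The hexagon identities and naturality give
$M^\pm(w)M^\pm(w')=M^\pm(mJ(w\o w'))$. Take $w'=v_\nu$ with $\nu\in\La$, and put
$w''=mJ(w\o v_\nu)$. We obtain
\[
\bar\jmath(w'')=K'_\nu\,\bar\jmath(w)\,(K'_\nu)\inv,\qquad
j(w'')=K_\nu\,j(w)\,K_\nu\inv.
\]
So $\tau'$ intertwines conjugation by $K'_\nu$ with conjugation by $K_\nu$. If
$\tau'$ has a nonzero component from weight $-\de$ to weight $-\ga$, it follows
that $K'_\nu(\de)=K_\nu(\ga)$ for all $\nu$. By \eqref{KK}, this means that
$K_\de=K'_\ga$ on $Q$. By \eqref{level}, $1\o\tau'$ therefore raises levels on
$U_k^+\o U_k^-$ by positive integers when $k>0$. In particular, it is nilpotent
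there.

Now $J_k=(1\o\tau')(J_k+X_k)$, where $X_k=\sum_{0<r\le k}(\Th\inv)_rJ_{k-r}$. By
induction on $k$, the levels of $X_k$ are nonnegative integers. The result follows
from $J_k=\sum_{r\ge1}(1\o\tau')^rX_k$.
\end{proof}

\begin{lem}
\label{linear}
Let $D=\sum_{k>0}D_k$, with $D_k\in U_k^+\o U_k^-$, satisfy
$D_{12,3}+D_{12}=D_{1,23}+D_{23}$. Then $D$ is a linear combination of the
$e_{T\al}\o f_\al$ with $\al\in\Ga_\sig$. In particular, $D$ has level $1$.
\end{lem}

\begin{proof}
The middle leg of $D_{12,3}-D_{23}$ has degree $\ge0$, and that of
$D_{1,23}-D_{12}$ has degree $\le0$. So on both sides, the terms with a middle leg
of nonzero degree vanish. This says that both legs of each weight component of
$D$ are skew-primitive. By (F1), $D=\sum t_{\be\al}\,e_\be\o f_\al$. The remaining
terms give $t_{\be\al}K_\be=t_{\be\al}K'_\al$.
\end{proof}

By Proposition~\ref{cone}, the part of $J$ of level $1$ satisfies the equation of
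Lemma~\ref{linear}. So it equals $\sum_{\al\in\Ga}t_\al\,e_{T\al}\o f_\al$, with
$\Ga\subset\Ga_\sig$ and all $t_\al\ne0$. Conjugating $J$ by an element of the
torus $\Hom(P,\C^\times)$ gives an isomorphic functor. Since the $T\al-\al$ are
linearly independent, we may thus assume that $t_\al=q_\al-q_\al\inv$. If
$J\ne J_\Ga$, the part of lowest level of $J-J_\Ga$ has level at least $2$, by
\eqref{first}. But it satisfies the equation of Lemma~\ref{linear}, because both
$J$ and $J_\Ga$ are twists. Hence $J=J_\Ga$, and $F\simeq F_{c,\Ga}$.

It remains to compare the functors $F_{c,\Ga}$. The element $q^{2\rho}$ is a tensor
automorphism of $F_{c,\Ga}$, so $g$ commutes with it and preserves each $V_d$.
Conjugation by a one-parameter subgroup along $\ell$ contracts $J_\Ga$ to $1$. As
$g$ depends polynomially on $J_\Ga^{\pm1}$, it contracts $g$ to $q^{2\rho}$. So $g$
has the single eigenvalue $q^d$ on $V_d$, and the grading of
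Section~\ref{triang} is the usual one. We may then take $x_\la=v_\la$, and
$\Psi$ is the identity.

An isomorphism $F_{c,\Ga}\to F_{c',\Ga'}$ therefore preserves the lines $\C v_\la$.
So the $2$-cocycle $c'/c$ is symmetric on $P^+$, hence on $P$, and it is a
coboundary. Changing $c$ by a coboundary affects neither $\sig$ nor the
isomorphism class of the functor, so assume that $c=c'$. The isomorphism acts on
the $v_\la$ like an element $t$ of the torus. By \eqref{Psi}, it is equal to $t$.
Then $t$ conjugates $J_\Ga$ into $J_{\Ga'}$, and $\Ga=\Ga'$ by \eqref{first}.
\qed

\section{Proof of Theorem~\ref{main}}
\label{proofmain}

Part (a) holds by construction. The comodules of a quantum $\SL(n)$ with parameter
$q$ form a category $\CC_q^\om$, on which the forgetful functor preserves
dimensions. So (b) follows from Theorem~\ref{fiber} by Tannakian reconstruction.

For (c), the diagram automorphism clearly induces isomorphisms, and these exchange
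the $n$-dimensional comodule $V$ with its dual. As no other simple comodule has
dimension $n$, we only need to consider an isomorphism
$\A_q(\sig,\Ga)\to\A_q(\sig',\Ga')$ that carries $V$ to $V$. Let $v_1,\dots,v_n$
be a basis of $V$, of weights $\eps_1,\dots,\eps_n$. On $V$ we have
$g=q^{2\rho}$, and the isomorphism commutes with the squared antipode. So it is
given on $V$ by a diagonal matrix.

Let $\pi$ be the projection of $V\o V$ onto $V_{2\eps_1}$ in $\CC_\sig$. Our
diagonal matrix conjugates $J_\Ga\inv\pi J_\Ga$ into the corresponding projection
for $(\sig',\Ga')$. By \eqref{first}, the component of weight $0$ of
$J_\Ga\inv\pi J_\Ga$ is $\pi$. So $\pi$ is the same for both data. Applying the
$f_\al$ to $v_r\o v_r$ shows that the image of $\pi$ contains
\[
v_s\o v_r+q\inv\sig(\eps_r-\eps_s,\eps_r)\,v_r\o v_s\qquad(r<s).
\]
These coefficients determine $\sig$. Indeed,
$\sig(\eps_r-\eps_s,\eps_s)=\sig(\eps_r-\eps_s,\eps_r)$, and
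$\eps_r-\eps_s=(\eps_r-\eps_k)+(\eps_k-\eps_s)$ for any $k$. Thus $\sig=\sig'$.

Let $\al=\eps_r-\eps_{r+1}\in\Ga_\sig$ and $T\al=\eps_s-\eps_{s+1}$. The component
of $J_\Ga\inv\pi J_\Ga$ of weight $T\al-\al$ is
$(q-q\inv)[\pi,e_{T\al}\o f_\al]$ if $\al\in\Ga$, and zero otherwise. The operator
$e_{T\al}\o f_\al$ has rank one, and it sends $v_{s+1}\o v_r$ to a multiple of
$v_s\o v_{r+1}$. A basis vector $v_a\o v_b$ is an eigenvector of $\pi$ only if
$a=b$, and the same holds for the transpose of $\pi$. So the commutator could only
vanish if $s=r+1$ and $s+1=r$, which is absurd. Hence $\Ga=\Ga'$.
\qed

\section{Proof of Theorem~\ref{torus}}
\label{prooftorus}

Let $F$ be a fiber functor on the representations of an affine group scheme over a
field, and let $A$ be its cotriangular Hopf algebra. Let $A_{\min}$ be the
quotient of $A$ by the radical of its $R$-form; $F$ is \emph{minimal} if
$A=A_{\min}$. For a module $W$, let $\HH_W\subset\End F(W)$ be the algebra spanned
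by the operators $(1\o\xi)F(\flip_{W',W})(w\o\cdot\,)$, for all $W'$. By
construction, $\HH_W$ is dual to the coefficient coalgebra of $F(W)$ over
$A_{\min}$. A linear map is $A_{\min}$-colinear if and only if it commutes with
these operators, and it suffices to check this for $W'$ in a set of tensor
generators.

Now let $G\subset\GL(V)$ be reductive, with $V=\C^n$. Let $F$ be the fiber functor
of a minimal cocycle on $G$. A \emph{tensor module} is a direct sum of modules
$V^{\o a}\o V^{*\o b}$. Since $\GL(V)/G$ is affine, $G$ is the stabilizer of an
element $t$, with closed orbit, of some tensor module.

Fix bases of $F(V)$ and $F(V^*)$. Let $\OO\subset\C$ be a finitely generated ring
containing $1/n!$, the coordinates of $t$ and of $F(t)$, and the entries of the
images under $F$ of the flips, evaluations and coevaluations of $V$ and $V^*$. Fix
an ultrafilter on the set of maximal ideals $\m$ of $\OO$ that contains all
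nonempty open sets. We say that a property holds for \emph{most} $\m$ if it holds
on a member of this ultrafilter. The field $k=\OO/\m$ is finite, and for most $\m$
its characteristic $p$ exceeds any given bound.

\subsection*{Step 1: reduction of $F$}
Over $\Z$, the morphisms between tensor modules of $\GL(n)$ are spanned by those
built from flips, evaluations and coevaluations, and their formation commutes with
base change \cite{DP}. So $F$ reduces to a monoidal functor $F_\m$ on the direct
summands of tensor modules over $k$. As $p>n$, these are all the tilting modules.
The functor $F_\m$ preserves dimensions, because it does so on the exterior powers
of $V$ and $V^*$, which generate the Grothendieck ring.

We extend $F_\m$ to all modules, following the idea of \cite{CEH}. The bounded
derived category of $\GL(n)_k$-modules is the bounded homotopy category of tilting
modules. Represent a module $W$ by a complex $X$ of tilting modules. For a large
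Steinberg module $\mathrm{St}$, the module $\mathrm{St}\o W$ is tilting, by Kempf's
vanishing theorem and the self-duality of $\mathrm{St}$ up to a character. So
$F_\m(\mathrm{St})\o F_\m(X)$, and hence $F_\m(X)$, has cohomology only in degree
$0$. Thus $W\mapsto H^0F_\m(X)$ is a dimension-preserving fiber functor over $k$,
which we still denote by $F_\m$.

\subsection*{Step 2: the support of $F_\m$ is finite}
Let $\mathcal D$ be the symmetric category of comodules over the Hopf algebra
$A_{\min}$ of $F_\m$, with scalars extended to $\bar k$. Its objects are
subquotients of images of $\GL(n)$-modules. The image of the algebra of functions
on $\GL(n)$ is a nonzero commutative ind-algebra in $\mathcal D$, over which these
images become free. Let $\mathbb A$ be a simple quotient of it. Subquotients of
free $\mathbb A$-modules of finite rank are free. So
$X\mapsto\Hom(\mathbf1,\mathbb A\o X)$ is a symmetric fiber functor over the field
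$\Hom(\mathbf1,\mathbb A)$. By \cite[Corollaire~6.20]{De}, there is also one over
$\bar k$. Hence $\mathcal D=\Rep H$ for a closed subgroup scheme
$H\subset\GL(n)_{\bar k}$, and $F_\m$ factors through a minimal fiber functor on
$\Rep H$.

The Frobenius twists $V^{(r)}$ all have dimension $n$. So, in any bases, the images
under $F_\m$ of the flips of $(V\oplus V^*)\o V^{(r)}$ are matrices of a fixed size
over the \emph{finite} field $k$. Two of them coincide, say for $r<s$. Then
$V^{(r)}\simeq V^{(s)}$ as $H$-modules. So for some matrix $a$, $H$ satisfies the
equation $\mathrm{Fr}^s(h)=a\,\mathrm{Fr}^r(h)\,a\inv$, and this equation defines a
finite scheme. Thus $H$ is finite.

It follows that the fiber functor on $\Rep H$ preserves dimensions, since these are
Frobenius--Perron dimensions. In particular, as a linear functor it is isomorphic
to the forgetful one.

\subsection*{Step 3: $H$ is almost dense in the reduction of $G$}
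The reduction of $F(t)$ braids trivially with $F_\m(V\oplus V^*)$. So it
corresponds to an $H$-invariant tensor $t_\m$. Complete contractions of copies of
the components of a tensor can be computed after applying a fiber functor. So can
the rank of the map $x\mapsto x\cdot t$ on $\mathfrak{gl}(V)=V\o V^*$. Hence the
contractions of $t_\m$ are the reductions of those of $t$, and for most $\m$ the two
ranks agree.

The ultraproduct of the fields $\bar k$ is an algebraically closed field containing
$\OO$. Over this field, the tensors $(t_\m)$ and $t$ have the same polynomial
invariants, and their orbits have the same dimension. As the orbit of $t$ is closed,
they are conjugate. So for most $\m$, after conjugation, $H$ lies in the stabilizer
$G_\m$ of the reduction of $t$. For most $\m$, this stabilizer is smooth and
reductive, with the root datum of $G$.

Fix a tensor module $W$. Let $C_W(\cdot)$ denote the space spanned by its matrix
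coefficients on a given group. For most $\m$, we have
\[
\dim C_W(H)=\dim\HH_W(F_\m)\ge\dim\HH_W(F)=\dim C_W(G)\ge\dim C_W(G_\m).
\]
The two equalities come from minimality. The first inequality holds because a
nonzero minor stays nonzero, and the second one because finitely many linear
relations persist. Therefore
\begin{equation}
\label{dense}
\text{for each $W$ and most $\m$, the restriction $C_W(G_\m)\to C_W(H)$ is
injective.}
\end{equation}

\subsection*{Step 4: $\Lie H$ is central}
Let $B$ be the image of the algebra of functions on $H$ under the minimal fiber
functor. It is a Galois object. In particular, $H$ acts on the algebra $B$, with
$B^H=\bar k$, and the natural map $B\o\bar kH\to\End B$ is bijective, where
$\bar kH$ is the group algebra. It is also a Galois object for $A_{\min}$, and it is
commutative with respect to the $R$-form. These two properties express each operator
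of $\HH_B$ in the form $b\mapsto\sum b_rbb'_r$. So an ideal of $B$ is an
$A_{\min}$-subcomodule, hence it is $0$ or $B$ (compare \cite[Section~2]{G3}). Thus
$B=\End M$ for some vector space $M$.

By \eqref{dense} for $W=V\o V^*$, the subspace $\Lie H$ is invariant under $G_\m$.
So $\mathfrak a=[\Lie G_\m,\Lie H]$ is a $G_\m$-invariant semisimple ideal contained
in $\Lie H$. Suppose that $\mathfrak a\ne0$. For large $p$, its Killing form is
nondegenerate, and $H^1(\mathfrak a,\bar k)=H^2(\mathfrak a,\bar k)=0$. All
derivations of $B$ are inner, so there is a unique Lie algebra map
$\mathfrak a\to B$, $x\mapsto b_x$, with $x\cdot b=[b_x,b]$. By uniqueness, it is
$H$-equivariant.

Let $(x_r)$ and $(x^r)$ be dual bases of $\mathfrak a$. Then $\sum b_{x_r}b_{x^r}$ is
$H$-invariant, hence a scalar. Expanding the commutators, we find
\[
\sum_rx_r\cdot(x^r\cdot b)=2\sum_rb_{x_r}\,(x^r\cdot b)\qquad(b\in B).
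\]
Thus $1\o\sum x_rx^r=2\sum b_{x_r}\o x^r$ in $B\o\bar kH$. This forces
$\sum x_rx^r\in\mathfrak a$, contrary to the Poincar\'e--Birkhoff--Witt theorem for
restricted enveloping algebras. So $\mathfrak a=0$, and $\Lie H$ lies in the Lie
algebra of the central torus of $G_\m^0$. Hence $H^0$ contains no copy of
$\boldsymbol\al_p$, and it is diagonalizable \cite[IV, \S3]{DG}.

\subsection*{Step 5: $H$ satisfies a fixed identity}
Write $H=H^0\rtimes\Omega$, with $\Omega=H(\bar k)$. Let $\tilde H$ be the central
extension of $H$ by $\mathbf G_m$ that acts on $M$. Tensoring with $M$ identifies
the $\tilde H$-modules of weight $-1$ for $\mathbf G_m$ with the $H$-equivariant
$B$-modules. By the Galois property, these form a category equivalent to vector
spaces.

The preimage of $H^0$ in $\tilde H$ is diagonalizable. Its characters of weight $-1$
form a torsor $Y$ under the character group $X$ of $H^0$, and $\Omega$ acts on $Y$ by
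affine maps. By Clifford theory, a twisted group algebra of the stabilizer
$\Omega_y$ of a point $y\in Y$ is a matrix algebra. Its simple module has dimension
$|\Omega_y|^{1/2}$, and it is free over a Sylow $p$-subgroup of $\Omega_y$. Hence $p$
does not divide $|\Omega_y|$.

So the kernel $\Omega_1$ of the action on $Y$ is a subgroup of $\GL(n,\bar k)$ of
order prime to $p$. By Jordan's theorem, it has an abelian subgroup $\Omega_2$ of
index bounded in terms of $n$. Squaring the bound, we may take $\Omega_2$
characteristic (Chermak--Delgado). Let $\Omega_0\subset\Omega$ consist of the
elements that act trivially on $X$ and on $\Omega_1/\Omega_2$. Since $X$ is generated
by the weights of $V$, this normal subgroup also has index bounded in terms of $n$.
It acts on $Y$ by translations. So its first derived group lies in $\Omega_1$, its
second one lies in $\Omega_2$, and its third one is trivial. It also centralizes
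$H^0$.

Let $w$ be the word in eight letters that defines solvability of derived length at
most $3$. We have shown that the scheme $H$ satisfies $w(h_1^N,\dots,h_8^N)=1$, for
an integer $N>0$ that depends only on $n$. The entries of this identity lie in
$C_W^{\o8}$ for a fixed tensor module $W$. By \eqref{dense}, the identity holds on
$G_\m$ for most $\m$, hence on $G$. The $N$-th powers are dense in $G^0$, so $G^0$ is
solvable. Being reductive, it is a torus.
\qed

\begin{proof}[Proof of Corollary~\ref{classical}]
Let $\A$ be a quantum $\SL(n)$ with $q^2=1$. Its comodules form the category
$\Rep\SL(n)$, twisted by a $3$-cocycle on $\Z/n$. This cocycle becomes a coboundary
on $\Z$, so restriction gives a dimension-preserving fiber functor on $\Rep\GL(n)$.
That is, we get a cocycle $J$ and a surjection $\OO(\GL(n))^J\to\A$ that sends $\det$
to $1$. The quotient by $\det-1$ is spanned by the coefficients of the simple modules
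whose highest weight has last coordinate $0$, and these are independent in $\A$. So
the kernel is generated by $\det-1$.

If the support $H$ is reductive, Theorem~\ref{torus} applies. Otherwise, $H$
preserves the proper nonzero subspace of $V$ fixed by its unipotent radical.

In the compact case, the image of the flip of $V\o V$ is unitary, being the
reflection in a subcomodule. Its coefficients generate a finite-dimensional algebra
that contains the coefficients of its inverse. This algebra is therefore $\HH_V$, and
it is closed under taking adjoints. So the faithful $H$-module $V$ is semisimple, and
$H$ is reductive.
\end{proof}

\section*{Appendix: Eigenvalues of a tensor automorphism}
\renewcommand{\thesection}{A}
\setcounter{df}{0}
\setcounter{equation}{0}

For the symmetric categories $\Rep G$, Etingof and Gelaki \cite{EG2} recently obtained
a closely related result, and deduced that the squared antipode of a twisted function
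algebra is locally unipotent. The version below uses only the fusion rules.

\begin{prop}
\label{eigen}
Let $F$ be a dimension-preserving fiber functor on $\CC_q^\om$, and let $g$ be a tensor
automorphism of $F$. Let $t\in\Hom(P,\C^\times)$ satisfy $\tr(g|F(V))=\tr(t|V)$ for
all $V$. Then for every homomorphism $\val:\C^\times\to\Q$, the eigenvalues of $g$ on
$F(V)$ and those of $t$ on $V$ have the same images under $\val$, with multiplicities.
\end{prop}

\begin{proof}
The eigenvalues of $g$ generate a finitely generated group $X=X_0\times\Z^d$, with
$X_0$ finite. They define a ring homomorphism $\phi$ from the Grothendieck ring
$\Z[P]^W$ to $\Z[X]$, where $W$ is now the Weyl group. For each character $\chi$ of
$X$, the composite $\chi\phi$ is evaluation at some $t_\chi\in\Hom(P,\C^\times)$.

Suppose that $\chi$ is unitary, so that $|\tr(t_\chi|V)|\le\dim V$ for all $V$. By
Weyl's character formula, the orbit sum $\sum_{\mu\in W\la}e^{k\mu}$ is a signed sum of
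at most $|W|$ simple characters, whose dimensions grow polynomially in $k$. So the
power sums $\sum_{\mu\in W\la}t_\chi(\mu)^k$ grow polynomially. This gives
$|t_\chi(\mu)|\le1$ for all $\mu\in P$, and hence $|t_\chi(\mu)|=1$.

For a character $\zeta$ of $X_0$, let $\phi_\zeta:\Z[P]^W\to\C[\Z^d]$ be the induced
map. The polynomial
\[
\prod_\zeta\phi_\zeta\Bigl(\prod_{\mu\in W\la}(y-e^\mu)\Bigr)\in\Z[\Z^d][y]
\]
is monic in $y$. By the previous paragraph, its Mahler measure is $1$. A theorem of
Boyd \cite{Bo} and Smyth \cite{Sm} says that an integer Laurent polynomial of Mahler
measure $1$ is, up to sign, a monomial times a product of cyclotomic polynomials
evaluated at monomials. So its roots in $y$ are roots of unity times monomials with
exponents in $\Q^d$. Extending $\phi_\zeta$ to $\Z[P]$, we find homomorphisms
$\eps_\zeta:P\to\C^\times$, of finite order, and $a_\zeta:P\to\Q^d$, such that
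$\phi_\zeta$ is the restriction of $e^\mu\mapsto\eps_\zeta(\mu)[a_\zeta(\mu)]$.

The map $\val$ kills $X_0$, and it extends linearly to $\Q^d$. Write
$\val a_\zeta(\mu)=(\mu,h_\zeta)$, where we may take $h_\zeta$ dominant. With $s$ an
indeterminate, we get
\begin{equation}
\label{series}
\sum_x\zeta(x)\,s^{\val(x)}=\sum_\mu\eps_\zeta(\mu)\,s^{(\mu,h_\zeta)},
\end{equation}
where $x$ runs over the eigenvalues of $g$ on $F(V)$ and $\mu$ over the weights of $V$,
with multiplicities. Taking $\zeta=1$ and $s=1$ shows that $\eps_1=1$. So the $\val(x)$
are the numbers $(\mu,h_1)$. On the other hand, if $\zeta_0$ is the inclusion of $X_0$
in $\C^\times$, then the $\val t(\mu)$ are the numbers $(\mu,h_{\zeta_0})$. It remains to
show that $h_\zeta=h_1$ for all $\zeta$.

Take $V=V_{Nh_1}$, for a suitable $N>0$. Exactly one $x$ attains the maximum of
$\val(x)$, so the left side of \eqref{series} has degree $N(h_1,h_1)$. The right side
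has degree at most $N(h_1,h_\zeta)$. Next take $V=V_{Nh_\zeta}$. The right side has
degree $N(h_\zeta,h_\zeta)$, and the left side has degree at most $N(h_\zeta,h_1)$.
Adding the two inequalities gives $(h_1-h_\zeta,h_1-h_\zeta)\le0$.
\end{proof}

\end{document}
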